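# Existence and regularity of optimal liquid crystal drops of arbitrary shape

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the problem of Lin and Poon: minimize the sum of the Oseen–Frank energy and a weak anchoring energy with respect to both the director and the shape of a drop of given volume. Minimizers were known to exist only under a priori geometric restrictions on the shape. We remove these restrictions, for every volume and for all elastic constants satisfying the strict Ericksen inequalities. The optimal drop is a bounded open set with Ahlfors regular boundary, its director has no interior defects, and its energy equals the infimum over smooth drops. For elliptic anchoring, the reduced boundary is of class $C^{1,\beta}$ outside a negligible set, and small drops are $C^{1,\beta}$ perturbations of a Wulff shape. The starting point is the treatment of fields on unknown domains developed by Bresciani, Friedrich, and Mora-Corral for elastic bodies undergoing failure.

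## 1. Introduction

### 1.1. Motivation and overview

A liquid crystal drop suspended in an isotropic fluid is described by the region $\Omega\subset\mathbb R^N$ that it occupies and by a director field $n$ on $\Omega$. Equilibrium states minimize

$$
\int_\Omega W(n,Dn)\,dx+\int_{\partial\Omega}\psi(n,\nu_\Omega)\,d\mathscr H^{N-1}\qquad\text{subject to } |\Omega|=V. \tag{1.1}
$$

Here $W$ is the Oseen–Frank density, and the anchoring density $\psi$ couples the director with the outer normal.

The existence of minimizers is delicate because the energy controls only the area of $\partial\Omega$. Along a minimizing sequence there is no uniform extension operator, Poincaré inequality, or trace inequality for the directors. Moreover, two parts of the drop with different directors may come into contact. Previous existence results exclude these phenomena by assumption. Our aim is to solve (1.1) without any such assumption.

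We use an idea of Bresciani, Friedrich, and Mora-Corral [5], who study fields defined on the unknown deformed configuration of an elastic body. They extend the field by a constant, so that a single map of special bounded variation records both the field and the boundary of its domain. A collapsing cavity may then turn into a jump of the field. The jump energy is not lower semicontinuous by itself, but its sum with the boundary energy is. For drops, this leads to an energy that charges the two sides of a jump separately, and gives weak minimizers.

Most of the work consists in showing that weak minimizers are actual drops. The two-sided energy makes it advantageous to remove any portion of liquid that is weakly attached to the rest. This yields an isoperimetric inequality in which the existing boundary costs nothing. From it we recover the missing Poincaré and trace inequalities, as consequences of minimality. One blow-up argument then gives energy decay both in the interior and at flat boundary points.

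### 1.2. Literature on liquid crystal drops

Virga [25] solved (1.1) for constant directors by the Wulff construction. Lin and Poon [21] formulated the full problem and proved existence among convex domains. Li and Wang [19] treated the one-constant energy among $M$-uniform outer-minimizing domains. Axisymmetric drops were studied in [23], and planar drops with tangential anchoring in [16]. For diffuse-interface approximations, see [18, 22]. To our knowledge, no existence theorem for (1.1) without restrictions on the shape was available. On a fixed domain, minimizers may have point defects [27]; see [9] for recent boundary regularity under strong anchoring. Directors in $SBV$ on fixed domains were proposed in [2].

Besides [5], we borrow from several works on free discontinuities.

- Extensions by zero with two-sided boundary energies are used for Robin problems in [6, 7], and the double counting of collapsed voids appears in [4].
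- Isoperimetric inequalities derived from quasiminimality go back to [10].
- The interior decay argument follows the scheme of [11], extended to sphere-valued maps in [8].
- The alternation of energy decay and flatness is familiar from optimal design [20] and from the Mumford–Shah problem [1].
- The small-volume regime for the anisotropic perimeter with a potential is studied in [14].

### 1.3. Main results

Let $N\ge2$, let $S$ be the unit sphere of $\mathbb R^N$, and let $Z\subset\mathbb R^M\setminus\{0\}$ be a smooth compact manifold without boundary. The basic case is $N=3$ and $Z=S$. We use the following assumptions.

- **(W) Elastic energy.** $W=Q+L$, where $Q(z,\cdot)$ is a positive definite quadratic form on $\mathbb R^{M\times N}$ and $L(z,\cdot)$ is affine. Their coefficients are smooth in $z\in Z$.
- **(A1) Convex anchoring.** $\psi\colon Z\times\mathbb R^N\to[0,\infty)$ is convex and positively one-homogeneous in its second variable. It is positive and Lipschitz on $Z\times S$.
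- **(A2) Elliptic anchoring.** $\psi$ is smooth on $Z\times S$, and $D^2_\nu\psi(z,\nu)$ is positive definite on $\nu^\perp$.

We set $\psi(0,\cdot):=0$. A *drop* is a pair $(\Omega,n)$, where $\Omega$ is a bounded open set whose boundary is countably rectifiable with finite $\mathscr H^{N-1}$-measure, and $n\in W^{1,2}(\Omega;Z)$. Let $\bar n$ be the extension of $n$ by zero. Denote by $\bar n^\pm$ its traces on $\partial\Omega$, with the normal $\nu$ pointing to the plus side. We define

$$
\mathcal F(\Omega,n):=\int_\Omega W(n,Dn)\,dx+\int_{\partial\Omega}\big(\psi(\bar n^-,\nu)+\psi(\bar n^+,-\nu)\big)\,d\mathscr H^{N-1}.
$$

For Lipschitz sets, this is the energy in (1.1). In general, $\partial\Omega$ may contain *walls*, with liquid on both sides, and each face of a wall pays its own anchoring energy.

**Theorem 1.1 (Existence of optimal drops).** *Assume (W) and (A1), and let $V>0$. Then $\mathcal F$ attains its minimum $m(V)$ among all drops of volume $V$. After a modification on a set of zero volume, every minimizer has the following properties.*

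*(i) $n\in C^\infty(\Omega;Z)$.*

*(ii) There are $c,C>0$, independent of $V$, such that for $x\in\partial\Omega$ and $r\le c\min\{1,V^{1/N}\}$,*
$$
cr^{N-1}\le\mathscr H^{N-1}(\partial\Omega\cap B_r(x))\le Cr^{N-1},\qquad |\Omega\cap B_r(x)|\ge cr^N .
$$

*(iii) $\Omega$ has finitely many components, and it is connected if $L=0$.*

We call these minimizers *optimal drops*. The next result shows that allowing walls does not lower the infimum. It also covers nonconvex anchoring.

**Theorem 1.2 (Approximation by smooth drops).** *Assume (W). Let $\psi_0$ satisfy (A1) except possibly for convexity, and let $\psi$ be its convex envelope in $\nu$. Then $\psi$ satisfies (A1), and the infimum of (1.1) with density $\psi_0$ among Lipschitz drops equals $m(V)$. Every optimal drop is the limit, in $L^1$ for the extended directors, of a minimizing sequence of drops that are smooth up to the boundary.*

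**Theorem 1.3 (Regularity of the free boundary).** *Assume (W), (A1), and (A2). There are $\beta,V_0>0$ such that every optimal drop satisfies the following.*

*(i) Near $\mathscr H^{N-1}$-almost every point of the reduced boundary $\partial^*\Omega$, the set $\Omega$ is the subgraph of a $C^{1,\beta}$ function, and $n$ is Hölder continuous up to the boundary.*

*(ii) If $V\le V_0$, this holds near every point of $\partial\Omega$, and $\partial\Omega$ is diffeomorphic to a sphere. In particular, (1.1) has a minimizer among Lipschitz domains. As $V\to0$, up to translations and subsequences, $V^{-1/N}\Omega$ converges in $C^1$ to a Wulff shape.*

For large volumes, we neither exclude walls nor prove that they are smooth. Strong anchoring, where the angle between $n$ and $\nu$ is prescribed, is not covered.

### 1.4. Structure of the paper

Section 2 collects known results. Section 3 constructs weak minimizers, and Section 4 studies their regularity. Section 5 treats smooth approximation and small drops. Section 6 applies the results to specific models.

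## 2. Preliminaries

### 2.1. Notation

We write $\mathscr H:=\mathscr H^{N-1}$ and $B_r:=B_r(0)$. The relation $A\simeq A'$ means $\mathscr H(A\triangle A')=0$, and $A^{(1)}$ is the set of points of density one of $A$. Constants depend only on $N,Z,W,\psi$ unless otherwise stated. We fix $t_0>0$ such that the nearest-point projection $\Pi$ onto $Z$ is smooth on the closed $4t_0$-neighborhood of $Z$.

Adding a constant to $W$ does not change the minimizers at fixed volume. Hence we assume

$$
c|G|^2\le W(z,G)\le C(1+|G|^2), \tag{2.1}
$$

which already holds if $L=0$.

### 2.2. Maps of bounded variation

We refer to [1] for the standard theory. Let $\mathcal U$ be the class of maps $u\in SBV(\mathbb R^N;\mathbb R^M)$ with values in $Z\cup\{0\}$ such that $\nabla u\in L^2$ and $\mathscr H(J_u)<\infty$. We set

$$
E_u:=\{u\ne0\},\qquad K_u:=J_u\setminus\partial^*E_u,\qquad \Gamma_u:=\operatorname{supp}(\mathscr H\llcorner J_u).
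$$

Since $0\notin Z$, the set $E_u$ has finite volume and perimeter, and $J_u\simeq\partial^*E_u\cup K_u$. On $\partial^*E_u$ we use the outer normal, so that $u^+=0$. On $K_u$, both traces lie in $Z$. Define

$$
g_u:=\psi(u^-,\nu_u)+\psi(u^+,-\nu_u),\qquad
\mathcal E(u):=\int_{E_u}W(u,\nabla u)\,dx+\int_{J_u}g_u\,d\mathscr H .
$$

Note that $c\le g_u\le C$ on $J_u$. By [1, Proposition 4.4], every drop satisfies

$$
\bar n\in\mathcal U,\qquad \mathcal E(\bar n)\le\mathcal F(\Omega,n). \tag{2.2}
$$

If $f\in SBV$ is scalar and $J_f\subset J_u$ up to an $\mathscr H$-negligible set, the coarea formula gives, for open $U$,

$$
\int_{\mathbb R}\mathscr H\big(U\cap\partial^*\{f>t\}\setminus J_u\big)\,dt=\int_U|\nabla f|\,dx. \tag{2.3}
$$

**Theorem 2.1 (Ambrosio; [1, Theorems 4.8, 4.36, and 5.22]).** *Let $U$ be bounded and open. Let $(u_k)\subset SBV(U;\mathbb R^M)$ be such that $\|u_k\|_{L^2}$, $\|\nabla u_k\|_{L^2}$, and $\mathscr H(J_{u_k})$ are bounded.*

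*(i) A subsequence converges almost everywhere to a $GSBV$ map $u$, with $\nabla u_k\rightharpoonup\nabla u$ in $L^2$. The measure of the jump set is lower semicontinuous on every open subset of $U$.*

*(ii) If the $u_k$ take values in a compact set $Y$, then $u\in SBV$. In this case, $\int_{J_u}g(u^-,u^+,\nu_u)\,d\mathscr H$ is also lower semicontinuous on open sets, provided that for $a\ne b$*
$$
c|\nu|\le g(a,b,\nu)=\sup_j\,(X_j(a)-X_j(b))\cdot\nu
$$
*with $X_j\in C^0(Y;\mathbb R^N)$.*

### 2.3. Almost minimal sets

For a continuous map $\zeta$ with values in $Z$, possibly constant, set
$$P_\zeta(F;U):=\int_{U\cap\partial^*F}\psi(\zeta,\nu_F)\,d\mathscr H.$$
For a set of finite perimeter, $\partial F$ denotes the support of $D\chi_F$.

**Theorem 2.2 (Regularity of almost minimal sets; [3, 12]).** *Assume (A1) and (A2). There are $\varepsilon_*,\rho_*,\beta>0$ with the following property. Let $[\zeta]_{C^{0,1/2}(B_1)}\le\varepsilon_*$ and $0\in\partial F$. Suppose that*
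$$
P_\zeta(F;B_1)\le P_\zeta(F';B_1)+\varepsilon_*|F\triangle F'|^{1-\frac1{2N}}\qquad\text{whenever }F\triangle F'\subset\subset B_1,
$$
*and that, for some $e\in S$, the set $F$ agrees with $\{y\cdot e<0\}$ in $B_1\cap\{|y\cdot e|>\varepsilon_*\}$. Then, in $B_{\rho_*}$, the set $F$ is the subgraph of a function with $C^{1,\beta}$-norm at most one.*

This is the codimension-one case of the small-excess theorem for almost minimal currents. For variations in a ball of radius $s$, the error term is at most $C\varepsilon_*s^{1/2}\operatorname{Per}(F\triangle F')$, which is the form used in those references. Smallness of the excess follows from the last assumption by the usual compactness argument.

We also use the Wulff inequality [15]. If $\mathcal W_z$ is the convex body with support function $\psi(z,\cdot)$, then

$$
P_z(F;\mathbb R^N)\ge N|\mathcal W_z|^{1/N}|F|^{(N-1)/N}. \tag{2.4}
$$

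For $|F|>0$, equality holds only for translated dilates of $\mathcal W_z$.

## 3. Existence of weak minimizers

We assume (W) and (A1), and provisionally define $m(V):=\inf\{\mathcal E(u):u\in\mathcal U,\ |E_u|=V\}$.

### 3.1. Compactness and lower semicontinuity

**Lemma 3.1 (Lower semicontinuity).** *Let $(u_k)\subset\mathcal U$ have bounded energy and supports in a fixed ball. Up to a subsequence, $u_k\to u\in\mathcal U$ and $\chi_{E_{u_k}}\to\chi_{E_u}$ in $L^1$. Both terms of $\mathcal E$ are lower semicontinuous along this subsequence, on every open set.*

*Proof.* Compactness follows from Theorem 2.1, and the sets converge because $0$ is isolated in $Y:=Z\cup\{0\}$. For the bulk term, set $W(0,G):=|G|^2$ and apply Ioffe's theorem [1, Theorem 5.8].

For the surface term, let $\mathcal X$ be the set of $X\in C^0(Y;\mathbb R^N)$ such that $X(z)\cdot\xi\le\psi(z,\xi)$ for all $z$ and $\xi$. For $X\in\mathcal X$,
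$$
(X(a)-X(b))\cdot\nu\le\psi(a,\nu)+\psi(b,-\nu).
$$
Let $a\ne b$ and $s<1$. Choose subgradients $p$ of $\psi(a,\cdot)$ at $\nu$ and $q$ of $\psi(b,\cdot)$ at $-\nu$. Let $\eta_a,\eta_b\colon Y\to[0,1]$ be continuous, equal to one at $a$ and $b$ respectively, with small disjoint supports. By (A1), $X:=s(\eta_ap+\eta_bq)$ belongs to $\mathcal X$, and it attains $s$ times the right-hand side above. Since $\mathcal X$ is separable, Theorem 2.1(ii) applies. ∎

**Example 3.2 (A wall created in the limit).** Take two half-balls with different constant directors, separated by a flat gap of width $1/k$. The sets converge to a ball, but the limiting director is not Sobolev on that ball. The two faces of the gap become a wall, and $\mathcal E$ is continuous along the sequence. This is the analogue of the collapsing cavities in [5].

### 3.2. The volume constraint

For $\Lambda\ge1$, set $\mathcal E_\Lambda(u):=\mathcal E(u)+\Lambda\big||E_u|-V\big|$. A ball with constant director shows that $m(V)\le e_V:=C(V+V^{(N-1)/N})$.

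**Lemma 3.3 (Penalization).** *There is $C_*\ge1$ such that, for $\Lambda=\Lambda_V:=C_*(1+V^{-1/N})$, we have $\mathcal E_\Lambda(u)>m(V)$ whenever $|E_u|\ne V$.*

*Proof.* We may assume $\mathcal E_\Lambda(u)\le e_V$. For large $C_*$, this gives $||E_u|-V|\le V/2$. Put $t:=(V/|E_u|)^{1/N}$. By (W) and (2.1),
$$
m(V)\le\mathcal E(u(\cdot/t))\le\mathcal E(u)+C|t-1|\,(e_V+V)\le\mathcal E(u)+C(1+V^{-1/N})\big||E_u|-V\big| .
$$
It suffices to take $C_*$ larger than the last constant. ∎

Consequently, every minimizer $u$ of volume $V$ is *$\Lambda$-minimal* with $\Lambda=\Lambda_V$, meaning that

$$
\mathcal E(u)\le\mathcal E(v)+\Lambda|E_u\triangle E_v|\qquad\text{for all }v\in\mathcal U. \tag{3.1}
$$

### 3.3. Removing a portion of liquid

**Lemma 3.4 (Isoperimetric inequality inside the drop).** *Let $\Lambda\ge1$. Suppose that $u\in\mathcal U$ satisfies (3.1) for $v=u\chi_{\mathbb R^N\setminus A}$, for every $A\subset E_u$ of finite perimeter. There are $c_0,\eta,C>0$ such that the following holds for such sets $A$, with $r_0:=c_0/\Lambda$.*

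*(i) If $|A|\le|B_{r_0}|$, then*
$$
\int_A|\nabla u|^2dx+\mathscr H(J_u\cap A^{(1)})+\operatorname{Per}(A)\le C\,\mathscr H(\partial^*A\setminus J_u).
$$

*(ii) For $r\le r_0$ and every $x$,*
$$
\int_{B_r(x)}|\nabla u|^2dy+\mathscr H(J_u\cap B_r(x))\le Cr^{N-1}.
$$

*(iii) If $r\le r_0$ and $|A\cap B_r(x)|\le\eta r^N$, then*
$$
|A\cap B_{r/2}(x)|^{(N-1)/N}\le C\,\mathscr H\big(B_r(x)\cap\partial^*A\setminus J_u\big).
$$
*In particular, $|E_u\cap B_r(x)|>\eta r^N$ for $x\in\operatorname{supp}u$ and $r\le r_0$.*

*Proof.* (i) Removing $A$ saves the bulk energy in $A$ and the surface energy on $J_u\cap A^{(1)}$. At almost every point of $J_u\cap\partial^*A$, it replaces the trace on the side of $A$ by zero and leaves the other trace unchanged. This saves at least $\min_{Z\times S}\psi$. New jumps occur only on $\partial^*A\setminus J_u$. Therefore,
$$
\int_A|\nabla u|^2dx+\mathscr H\big(J_u\cap(A^{(1)}\cup\partial^*A)\big)\le C\,\mathscr H(\partial^*A\setminus J_u)+C\Lambda|A| .
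$$
Add $\mathscr H(\partial^*A\setminus J_u)$ to both sides. The isoperimetric inequality gives $\Lambda|A|\le Cc_0\operatorname{Per}(A)$, which can be absorbed for small $c_0$.

(ii) Apply (i) to $A=E_u\cap B_r(x)$.

(iii) Let $a(s):=|A\cap B_s(x)|$ and $p:=\mathscr H(B_r(x)\cap\partial^*A\setminus J_u)$. By (i) and the isoperimetric inequality,
$$a(s)^{(N-1)/N}\le C(p+a'(s))\qquad\text{for almost every }s<r.$$
If $a(r/2)^{(N-1)/N}>2Cp$, then $(a^{1/N})'\ge c$ on $(r/2,r)$. This is impossible for small $\eta$. The last claim is the case $A=E_u$, in which $p=0$. ∎

**Proposition 3.5 (Weak minimizers).** *The infimum $m(V)$ is attained, and every minimizer has compact support. If $V\le1$, a minimizer can be split into finitely many parts with disjoint compact supports that, after separate translations, form a minimizer supported in $B_{CV^{1/N}}$.*

*Proof.* Let $\Lambda=\Lambda_V$, and let $B_R$ have volume at least $V$. By Lemma 3.1, $\mathcal E_\Lambda$ has a minimizer $u_R$ among maps vanishing outside $B_R$. Since $\mathcal E_\Lambda(u_R)\le e_V$, we have $|E_{u_R}|\le2V$.

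Removal competitors are admissible, so Lemma 3.4(iii) applies. Hence $\operatorname{supp}u_R$ is covered by at most $\ell:=2V/(\eta r_0^N)$ open balls of radius $2r_0$. Each component of their union has diameter at most $4\ell r_0$. We translate the corresponding parts of $u_R$, keeping their supports disjoint, into the ball of radius
$$R_0:=C(1+\ell)^2r_0+CV^{1/N}.$$
This changes neither the energy nor the volume. Thus $u_{R_0}$ minimizes $\mathcal E_\Lambda$ among all compactly supported maps.

For arbitrary $v\in\mathcal U$, choose $R_j\to\infty$ with $\mathscr H(E_v^{(1)}\cap\partial B_{R_j})\to0$. Then $\limsup_j\mathcal E_\Lambda(v\chi_{B_{R_j}})\le\mathcal E_\Lambda(v)$. So $u_{R_0}$ minimizes $\mathcal E_\Lambda$ on $\mathcal U$, and it has volume $V$ by Lemma 3.3.

The covering argument applies to every minimizer. For $V\le1$, it gives $\ell\le C$ and $R_0\le CV^{1/N}$. ∎

## 4. Regularity of minimizers

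In this section, $u$ is $\Lambda$-minimal with $\Lambda\ge1$, and we write $E,J,K,\Gamma$ for the associated sets. Constants are independent of $u$ and $\Lambda$.

*Rescaling* a ball $B_r(x)$ means replacing $u$ by $u(x+r\,\cdot)$, without renaming it. The rescaled map satisfies (3.1) with $\Lambda r$ in place of $\Lambda$, for the energy

$$
\mathcal E_r(v):=\int_{E_v}rW(v,\nabla v/r)\,dy+\int_{J_v}g_v\,d\mathscr H .
$$

By (W),

$$
|rW(z,G/r)-Q(z,G)/r|\le C(|G|+r). \tag{4.1}
$$

**Definition 4.1 (Full and flat balls).** The ball $B_r(x)$ is *$\varepsilon$-full* if $\mathscr H(J\cap B_r(x))\le\varepsilon r^{N-1}$ and $|E\cap B_r(x)|\ge\frac12|B_r|$.

It is *$\varepsilon$-flat* if, for some $e\in S$, the set $\Gamma\cap B_r(x)$ lies in the slab $\{|(y-x)\cdot e|\le\varepsilon r\}$, and $E$ agrees almost everywhere with $\{(y-x)\cdot e<0\}$ in the rest of the ball.

### 4.1. Poincaré inequality and gluing

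**Lemma 4.2 (Poincaré and trace inequalities).** *There are $\varepsilon_0\in(0,c_0]$ and $q>2$ with the following property. Let $\Lambda r\le\varepsilon_0$, and let $B_r(x)$ be $\varepsilon_0$-full or $\varepsilon_0$-flat. After rescaling, there is $z\in Z$ such that*
$$
\|u-z\|_{L^q(E\cap B_{1/4})}+\int_{\partial^*E\cap B_{1/4}}|u^--z|\,d\mathscr H\le C\|\nabla u\|_{L^2(B_1)} .
$$

*Proof.* **Step 1 (Relative isoperimetry).** Let $A\subset E$ have finite perimeter, and put $p:=\mathscr H(B_1\cap\partial^*A\setminus J)$. The value of $p$ is the same for $E\setminus A$. We claim that

$$
\min\{|A\cap B_{1/2}|,\ |(E\setminus A)\cap B_{1/2}|\}\le Cp. \tag{4.2}
$$

If $A$ or $E\setminus A$ has volume at most $\eta$ in $B_1$, this follows from Lemma 3.4(iii).

Otherwise, let $D:=B_1$ in the full case and $D:=B_1\cap\{y\cdot e<-\varepsilon_0\}$ in the flat case. For small $\varepsilon_0$, both $A\cap D$ and $D\setminus A$ have volume at least $\eta/2$. The relative isoperimetric inequality in $D$ gives $c\le\operatorname{Per}(A;D)\le p+\varepsilon_0$, with $c$ independent of $\varepsilon_0$. Thus $p\ge c/2$ for small $\varepsilon_0$, and (4.2) holds again.

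Apply (4.2) to the level sets in $E$ of the components of $u$. By (2.3), the vector $a$ of their medians on $E\cap B_{1/2}$ satisfies
$$\|u-a\|_{L^1(E\cap B_{1/2})}\le C\|\nabla u\|_{L^1(B_1)}.$$
Since $|E\cap B_{1/2}|\ge c$ and $u\in Z$ on $E$, we may replace $a$ by a nearest point $z\in Z$.

**Step 2 (Higher integrability and traces).** Let $f\ge0$ be a bounded $SBV$ function that vanishes outside $E\cap B_1$ and has $J_f\subset J$. Applying Lemma 3.4(i) to its level sets and using (2.3), we obtain

$$
|Df|(\mathbb R^N)\le C\int|\nabla f|\,dy. \tag{4.3}
$$

Applied to powers of $f$, this gives $\|f\|_{L^{s^*}}\le C\|\nabla f\|_{L^s}$ for $1\le s<N$, where $s^*=Ns/(N-s)$.

Take $f=\phi\,\chi_E|u-z|$, with cut-off functions $\phi$ on finitely many balls shrinking from $B_{1/2}$ to $B_{1/4}$. Starting from Step 1 and using only exponents $s\le2$, we reach an exponent $q>2$. The trace estimate follows from (4.3), because $\int_{\partial^*E}f^-\,d\mathscr H\le|Df|(\mathbb R^N)$. ∎

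**Lemma 4.3 (Gluing).** *In the situation of Lemma 4.2, let $\delta>0$ satisfy $\|\nabla u\|_{L^2(B_1)}\le\delta$. Let $f\in C^1(\overline B_1;\mathbb R^M)$ with $\delta\|f\|_\infty\le t_0$. For $0<\rho<\rho'\le1/4$, put $h:=\rho'-\rho$ and $T:=B_{\rho'}\setminus\overline B_\rho$.*

*There is $w\in\mathcal U$ with $E_w=E$ and $\{w\ne u\}\subset\subset B_{\rho'}$, equal to $\chi_E\,\Pi(z+\delta f)$ in $B_{\rho+h/4}$, such that*

$$
\begin{aligned}
\int_T|\nabla w|^2dy&\le C\int_{T\cap E}\big(|\nabla u|^2+\delta^2|\nabla f|^2+h^{-2}|u-z-\delta f|^2\big)\,dy,\\
\mathscr H(K_w\cap B_{\rho'})&\le\mathscr H(K\cap T)+C\delta^2/h,\\
\int_{\partial^*E\cap B_{\rho'}}|w^--u^-|\,d\mathscr H&\le C\delta(1+\|f\|_\infty).
\end{aligned}
$$

*Proof.* Let $A_t:=E\cap\{|u-z|>t\}$. Lemma 4.2 gives $|A_{2t_0}\cap B_{1/4}|\le C\delta^2$, and therefore $\int_{A_{2t_0}\cap B_{1/4}}|\nabla u|\,dy\le C\delta^2$. By (2.3) and Fubini's theorem, we can choose $t\in(2t_0,3t_0)$ and $s\in(\rho+h/2,\rho')$ such that $A:=A_t\cap B_s$ has finite perimeter and
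$$
\mathscr H(\partial^*A\setminus J)\le C\delta^2/h .
$$

Let $\hat u:=z$ on $A$ and $\hat u:=u$ elsewhere. Choose a cut-off function $\phi$ equal to one on $B_{\rho+h/4}$, supported in $B_{\rho+h/2}$, with $|D\phi|\le C/h$. Define $w:=u$ outside $B_s$ and
$$
w:=\chi_E\,\Pi\big(\phi(z+\delta f)+(1-\phi)\hat u\big)\qquad\text{in }B_s .
$$
On $E\cap B_s$, the argument of $\Pi$ is within $3t_0$ of $z$, so $w$ is well defined.

On $A$, we have $|\hat u-z-\delta f|\le t_0\le|u-z-\delta f|$. The first estimate now follows from the chain rule.

The second estimate holds because $w$ has no walls in $B_{\rho+h/4}$, and new jumps lie in $\partial^*A\setminus J$.

Finally, $|w-z|\le C(|u-z|+\delta|f|)$ on $E\cap B_{\rho'}$. The third estimate follows from Lemmas 4.2 and 3.4(ii). ∎

### 4.2. Decay of the energy

For $\Sigma\in\{J,K\}$, define
$$
\omega_\Sigma^2(x,r):=r^{1-N}\Big(\int_{B_r(x)}|\nabla u|^2dy+\mathscr H(\Sigma\cap B_r(x))\Big).
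$$
Fix the exponents $\alpha:=1-\frac1{4N}$ and $\alpha_1:=1-\frac1{8N}$.

**Proposition 4.4 (Decay).** *There are $\tau\in(0,1/8)$, $\varepsilon_1\in(0,\varepsilon_0]$, and $\kappa\ge1$ such that $\Theta_\Sigma(x,r):=\omega_\Sigma^2(x,r)+\kappa\Lambda r$ satisfies*
$$
\Theta_\Sigma(x,\tau r)\le\tau^{\alpha_1}\Theta_\Sigma(x,r)
$$
*whenever $\Lambda r\le\varepsilon_1$ and one of the following holds:*

*(a) $\Sigma=J$ and $\mathscr H(J\cap B_r(x))\le\varepsilon_1r^{N-1}$;*

*(b) $\Sigma=K$ and $B_r(x)$ is $\varepsilon_1$-flat.*

*Proof.* It suffices to find $\tau,\varepsilon_1,C_1$ such that

$$
\omega_\Sigma^2(x,\tau r)\le\tau^{\alpha_1}\omega_\Sigma^2(x,r)+C_1\Lambda r. \tag{4.4}
$$

Indeed, we can then take $\kappa\ge C_1/(\tau^{\alpha_1}-\tau)$.

In case (a), we may assume that the ball is $\varepsilon_1$-full. Otherwise, the relative isoperimetric inequality and Lemma 3.4(iii) show that $u=0$ in $B_{r/2}(x)$, and there is nothing to prove.

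Fix $\tau<1/8$ with $C_0\tau<\tau^{\alpha_1}$, where $C_0$ is the constant found in Step 3 below. Suppose that (4.4) fails with $\varepsilon_1=1/k$ and $C_1=k$, for $\Lambda_k$-minimal maps in balls of radius $r_k$. We may assume that the same case, (a) or (b), occurs for all $k$.

**Step 1 (Compactness).** Let $u_k$ be the rescaled maps, let $\omega_k^2$ be the values of $\omega_\Sigma^2$ on the original balls, and set $\delta_k:=r_k^{1/2}\omega_k$. Then $\omega_k\le C$ and $\|\nabla u_k\|_{L^2(B_1)}\le\delta_k$. The failure of (4.4) implies

$$
r_k\le\Lambda_kr_k=o(\omega_k^2),\qquad \delta_k=o(\omega_k^2),\qquad\delta_k\to0. \tag{4.5}
$$

Take $z_k$ from Lemma 4.2 and put $v_k:=\chi_{E_k}(u_k-z_k)/\delta_k$. Up to a subsequence, $z_k\to z$ and $\chi_{E_k}\to\chi_D$ in $L^1(B_{1/4})$. Here $D=B_{1/4}$ in case (a), and $D$ is a half-ball in case (b).

By Lemma 4.2 and Theorem 2.1, we may assume that $v_k\to v$ in $L^2(B_{1/4})$ and $\nabla v_k\rightharpoonup\nabla v$. The jump measures tend to zero on compact subsets of $D$. Hence $v\in W^{1,2}(D)$, with $\|\nabla v\|_{L^2}\le1$. Since $z_k+\delta_kv_k\in Z$ on $E_k$, the map $v$ takes values in the tangent space $T_zZ$.

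The measures
$$
\mu_k:=\chi_{E_k}Q(u_k,\nabla v_k)\,dy+\omega_k^{-2}g_{u_k}\,\mathscr H\llcorner\Sigma_k
$$
are bounded on $B_1$. Let $\mu$ be a weak-$*$ limit. For $\rho<1/4$ with $\mu(\partial B_\rho)=0$, Ioffe's theorem gives

$$
\int_{D\cap B_\rho}Q(z,\nabla v)\,dy\le\mu(B_\rho). \tag{4.6}
$$

**Step 2 (Comparison).** Fix such a $\rho$, a radius $\rho'\in(\rho,1/4)$, and $f\in C^1(\overline B_1;T_zZ)$. Let $w_k$ be given by Lemma 4.3.

In case (b), we compare $u_k$ directly with $w_k$. Since $\psi$ is Lipschitz, their energies on $\partial^*E_k$ differ by $O(\delta_k)$.

In case (a), we also fill the cavities. We have
$$|B_1\setminus E_k|\le C\operatorname{Per}(E_k;B_1)^{N/(N-1)}=o(\omega_k^2).$$
So we can choose $s_k\in(\rho,\rho+h/4)$ with $\mathscr H(\partial B_{s_k}\setminus E_k^{(1)})=o(\omega_k^2)$. We redefine $w_k:=\Pi(z_k+\delta_kf)$ on the whole of $B_{s_k}$. The part of $\partial^*E_k$ that remains in $B_{\rho'}$ costs at most $C\omega_k^2\mu_k(T)$.

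In both cases, (4.1) and (4.5) show that the lower-order bulk terms, the volume term, and the new jumps contribute $o(\omega_k^2)$. Moreover, $\delta_k^{-1}D[\Pi(z_k+\delta_kf)]\to Df$ uniformly. Dividing the minimality inequality by $\omega_k^2$ and passing to the limit, we obtain

$$
\mu(B_\rho)\le\int_{D\cap B_\rho}Q(z,Df)\,dy+C\mu(\overline T)+C\int_{D\cap T}\big(|Df|^2+h^{-2}|v-f|^2\big)\,dy .
$$

Let $\tilde v\in W^{1,2}(D;T_zZ)$ agree with $v$ outside $B_\rho$. We first let $f\to\tilde v$ in $W^{1,2}(D)$ and then let $\rho'\downarrow\rho$. This gives

$$
\mu(B_\rho)\le\int_{D\cap B_\rho}Q(z,\nabla\tilde v)\,dy. \tag{4.7}
$$

**Step 3 (Conclusion).** By (4.6) and (4.7), equality holds in (4.6), and $v$ locally minimizes $\int Q(z,\nabla v)\,dy$. Thus $v$ solves an elliptic system with constant coefficients, with the natural boundary condition on the flat face in case (b).

Since $Q(z,\cdot)$ is positive definite, the standard estimates by tangential difference quotients give $|\nabla v|\le C$ in $D\cap B_{1/8}$. Hence $\mu(\overline B_\tau)\le C\tau^N$.

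It follows that the upper limit of the ratios $\omega_\Sigma^2(x_k,\tau r_k)/\omega_k^2$ is at most $C_0\tau$, with $C_0$ independent of $\tau$. This contradicts the failure of (4.4). ∎

### 4.3. From weak minimizers to drops

**Proposition 4.5 (Lower density bound).** *There is $c_1>0$ such that*
$$
\mathscr H(J\cap B_r(x))\ge c_1r^{N-1}\qquad\text{for }x\in\Gamma\text{ and }\Lambda r\le c_1 .
$$
*In particular, $\Gamma\simeq J$.*

*Proof.* If $\Theta_J(y,s)\le\varepsilon_1$, Proposition 4.4(a) can be iterated, and $\mathscr H\llcorner J$ has $(N-1)$-dimensional density zero at $y$. On the other hand, it has density one at almost every point of $J$. Since $\Theta_J(y,s/2)\le2^{N-1}\Theta_J(x,s)$ for $y\in B_{s/2}(x)$, we deduce

$$
\Theta_J(x,s)>2^{1-N}\varepsilon_1\qquad\text{for }x\in\Gamma. \tag{4.8}
$$

By Lemma 3.4(ii), $\Theta_J(x,r)\le C$ when $\Lambda r\le\varepsilon_1$. Choose $j$ with $C\tau^{j\alpha_1}\le2^{1-N}\varepsilon_1$. If $\mathscr H(J\cap B_r(x))<\varepsilon_1\tau^{j(N-1)}r^{N-1}$, then Proposition 4.4(a) applies $j$ times, contradicting (4.8).

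The last claim follows because $\mathscr H\llcorner J$ has density zero at $\mathscr H$-almost every point outside $J$. ∎

*Proof of Theorem 1.1.* Let $u$ be any minimizer of $\mathcal E$ of volume $V$. Outside $\Gamma$, the map $u$ is Sobolev and $\chi_E$ is locally constant. Let $\Omega$ be the union of the components of $\mathbb R^N\setminus\Gamma$ on which $u\ne0$, and set $n:=u|_\Omega$.

Every ball centered on $\Gamma$ meets $E$ in positive measure, so $\partial\Omega=\Gamma$. By Propositions 3.5 and 4.5, $(\Omega,n)$ is a drop and $\mathcal F(\Omega,n)=\mathcal E(u)=m(V)$. By (2.2), it minimizes $\mathcal F$, and every minimizing drop agrees almost everywhere with one obtained in this way. Claim (ii) follows from Lemma 3.4 and Proposition 4.5.

Lemma 3.4(ii) and Morrey's growth theorem give $n\in C^{0,1/2}_{\rm loc}(\Omega)$. In a chart of $Z$, the map $n$ solves the Euler–Lagrange system of $W$. This system is uniformly elliptic, with smooth coefficients and a right-hand side of quadratic growth in the gradient. Continuous weak solutions of such systems are smooth [17, Chapter VI]. This proves (i).

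A component $\Omega'$ of $\Omega$ has finite perimeter and $\mathscr H(\partial^*\Omega'\setminus J)=0$. Lemma 3.4(i) forces $|\Omega'|>|B_{r_0}|$, so there are finitely many components.

Finally, let $L=0$, and suppose that $\Omega$ splits into two nonempty unions of components, of volumes $V_1$ and $V_2$. The energy is additive over the two parts, so $m(V)\ge m(V_1)+m(V_2)$. By dilation, $m(V_i)\ge(V_i/V)^{(N-1)/N}m(V)$. Since $m(V)>0$, this is a contradiction. ∎

**Remark 4.6 (Blow-up of the boundary).** For $\mathscr H$-almost every $x\in\Gamma$, with $\nu=\nu_u(x)$, the following hold as $t\to0$.

(a) The measures $\mathscr H\llcorner t^{-1}(\Gamma-x)$ converge weakly-$*$ to $\mathscr H\llcorner\nu^\perp$.

(b) $u(x+ty)\to u^\pm(x)$ in $L^1_{\rm loc}$ on the half-spaces $\{\pm y\cdot\nu>0\}$.

(c) $t^{-1}\operatorname{dist}(x+ty,\Gamma)\to|y\cdot\nu|$ locally uniformly.

The first two claims follow from $\Gamma\simeq J$. The third follows from (a) and Proposition 4.5.

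### 4.4. Regularity at flat points

We now also assume (A2). Write $\Theta:=\Theta_K$, and set $\varepsilon_2:=\min\{\varepsilon_1,\varepsilon_*/8,1/2\}$.

**Lemma 4.7 (Persistence of flatness).** *There is $\sigma\in(0,1/16)$ such that, for every $s\in(0,\sigma]$, there is $\gamma(s)>0$ with the following property. If $x\in\Gamma$, the ball $B_r(x)$ is $\varepsilon_2$-flat, and $\Theta(x,r)\le\gamma(s)$, then $B_{sr}(x)$ is $\varepsilon_2$-flat.*

*Proof.* **Step 1 (Almost minimality of the set).** Write $\Theta=\Theta(x,r)$, assume $\Theta\le\varepsilon_0$, and rescale. Apply Lemma 4.3 with $f=0$, $\rho=1/8$, $\rho'=1/4$, and $\delta=(r\Theta)^{1/2}\le\Theta$.

Given $F$ with $F\triangle E\subset\subset B_{1/8}$, replace $w$ by $z\chi_F$ in $B_{1/8}$. Comparing $u$ with this map, and using Lemmas 4.2 and 4.3 and (2.1), we obtain

$$
P_z(E;B_{1/8})\le P_z(F;B_{1/8})+C\Theta. \tag{4.9}
$$

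**Step 2 (Compactness).** Suppose that the conclusion fails for a fixed $s$, along a sequence with $\Theta_k\to0$. Up to a subsequence, $z_k\to z$ and $E_k\to E_\infty$ in $L^1(B_1)$.

Let $F\triangle E_\infty\subset\subset B_t$ with $t<1/8$. Insert $(F\cap B_t)\cup(E_k\setminus B_t)$ in (4.9). For almost every $t$, along a subsequence, the contribution of $\partial B_t$ vanishes in the limit. Together with lower semicontinuity, this shows that $E_\infty$ minimizes $P_z$ in $B_{1/8}$. Taking $F=E_\infty$ also gives $P_z(E_k;B_t)\to P_z(E_\infty;B_t)$.

Hence the perimeter of $E_k$ tends to zero on compact subsets of $B_{1/8}\setminus\partial E_\infty$. The measure of the walls also tends to zero. By Proposition 4.5, each such compact set is eventually disjoint from $\Gamma_k$. In particular, $0\in\partial E_\infty$.

Theorem 2.2 applies to $E_\infty$ in $B_{1/8}$. Thus, if $\sigma$ is small enough, $E_\infty$ agrees in $B_{2s}$ with a half-space through the origin, outside a slab of half-width $\varepsilon_2s/2$.

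For large $k$, the two caps of $B_s$ outside the slab of half-width $\varepsilon_2s$ do not meet $\Gamma_k$. On each cap, $\chi_{E_k}$ is constant, and it equals $\chi_{E_\infty}$ for large $k$. Therefore $B_s$ is $\varepsilon_2$-flat, a contradiction. ∎

**Proposition 4.8 (Flat points are regular).** *There are $\bar\varepsilon,\bar\rho>0$ with the following property. Let $x_0\in\Gamma$, let $\Lambda R\le\bar\varepsilon$, and let $B_R(x_0)$ be $\bar\varepsilon$-flat. Then, in $B_{\bar\rho R}(x_0)$, the set $\Gamma$ is the graph and $E$ is the subgraph of a $C^{1,\beta}$ function with uniformly bounded rescaled norm. Moreover, $u|_E$ has a Hölder continuous extension to this ball.*

*Proof.* **Step 1 (Iteration).** Choose $m$ so large that $\lambda:=\sigma\tau^m$ satisfies $\sigma^{1-N}\tau^{m\alpha_1}\le\lambda^\alpha$. Let $\gamma\le\varepsilon_2$ be smaller than $\gamma(\sigma\tau^i)$ for $0\le i\le m$. We will decrease $\gamma$ further below.

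Suppose that $x\in\Gamma$, that $B_r(x)$ is $\varepsilon_2$-flat, and that $\Theta(x,r)\le\gamma$. By Lemma 4.7, all the balls $B_{\sigma\tau^ir}(x)$ with $i\le m$ are $\varepsilon_2$-flat. Proposition 4.4(b) then gives $\Theta(x,\lambda r)\le\lambda^\alpha\Theta(x,r)$. By induction, for every $j\ge0$,

$$
B_{\lambda^jr}(x)\ \text{is $\varepsilon_2$-flat},\qquad\Theta(x,\lambda^jr)\le\gamma\lambda^{j\alpha}. \tag{4.10}
$$

To start the iteration, let $x\in\Gamma\cap B_{R/2}(x_0)$. For $s\le R/2$, the ball $B_s(x)$ is $(2\bar\varepsilon R/s)$-flat, and $\Theta(x,R/2)\le C$. Choose $\ell$ with $C\tau^{\ell\alpha_1}\le\gamma$, and set $r:=\tau^\ell R/2$. For small $\bar\varepsilon$, the ball $B_r(x)$ is $\gamma$-flat and Proposition 4.4(b) applies $\ell$ times. Thus (4.10) holds for all these points $x$.

Rescale $B_r(x_0)$, and note that $r\le\Lambda r\le\gamma$. By (4.10), every point of $\Gamma\cap B_1$ belongs to $\partial E$, and none is a point of density one of $E$. Hence $\Gamma=\partial E$ in $B_1$, and $\mathscr H(K\cap B_1)=0$.

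**Step 2 (Extension of the director).** For $x\in\Gamma\cap B_1$, Lemma 4.2 and (4.10) give points $z_j(x)\in Z$ with
$$
\lambda^{-jN}\int_{E\cap B_{\lambda^j/4}(x)}|u-z_j(x)|\,dy\le C(r\gamma)^{1/2}\lambda^{j(1+\alpha)/2}.
$$
We compare these averages on overlapping balls, using the volume bound in Lemma 3.4(iii). It follows that $\zeta(x):=\lim_jz_j(x)$ exists, and that its $C^{0,(1+\alpha)/2}$-seminorm on $\Gamma\cap\overline B_{1/16}$ is at most $C(r\gamma)^{1/2}$. Moreover, $\zeta=u^-$ almost everywhere on $\partial^*E$.

Take the Whitney extension of $\zeta$ from this compact set [24, Chapter VI], and compose it with $\Pi$. With $d:=\operatorname{dist}(\cdot,\Gamma)$, we obtain a continuous $Z$-valued map such that
$$
|D\zeta|^2\le Cr\gamma\,d^{\,\alpha-1}\qquad\text{in }B_{1/32}\setminus\Gamma .
$$
The upper and lower density bounds give $|\{d<t\}\cap B_{1/32}|\le Ct$. Since $2N(1-\alpha)=1/2$, the function $d^{\,\alpha-1}$ is uniformly bounded in $L^{2N}(B_{1/32})$.

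Set $\tilde n:=u$ on $E$ and $\tilde n:=\zeta$ elsewhere in $B_{1/32}$. The traces match and there are no walls, so $\tilde n\in W^{1,2}$. By Lemma 3.4(ii) and Hölder's inequality, $\int_{B_s(y)}|D\tilde n|^2\le Crs^{N-1}$ for all balls in $B_{1/32}$. Morrey's theorem gives $[\tilde n]_{C^{0,1/2}(B_{1/64})}\le C\gamma^{1/2}$.

**Step 3 (Conclusion).** Let $F\triangle E\subset\subset B_{1/64}$. Compare $u$ with the map that equals $\tilde n\chi_F$ in $B_{1/64}$ and $u$ outside. Since $W\ge0$,

$$
\begin{aligned}
P_{\tilde n}(E;B_{1/64})-P_{\tilde n}(F;B_{1/64})
&\le\int_{F\setminus E}rW(\zeta,D\zeta/r)\,dy+\Lambda r|E\triangle F|\\
&\le C\gamma\,|E\triangle F|^{1-\frac1{2N}} .
\end{aligned}
$$

For small $\gamma$, Theorem 2.2 applies in $B_{1/64}$. This concludes the proof. ∎

*Proof of Theorem 1.3(i).* By Remark 4.6, at almost every $x_0\in\partial^*\Omega$ all sufficiently small balls are $\bar\varepsilon$-flat. Apply Proposition 4.8. ∎

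## 5. Smooth approximation and small drops

### 5.1. Approximation from inside

*Proof of Theorem 1.2.* The inequalities
$$c|\nu|\le\psi_0(z,\nu)\le C|\nu|,\qquad \psi_0(z,\nu)\le(1+C|z-z'|)\psi_0(z',\nu)$$
pass to convex envelopes. Hence $\psi$ satisfies (A1). Since $\psi\le\psi_0$, the infimum among Lipschitz drops is at least $m(V)$.

Let $(\Omega,n)$ be an optimal drop, and put $u:=\bar n$ and $d:=\operatorname{dist}(\cdot,\Gamma)$.

**Step 1 (Boundary layers).** We claim that

$$
\lim_{t\to0}\frac1t\int_{\{d<t\}}\psi(u,-Dd)\,dy=\int_\Gamma g_u\,d\mathscr H. \tag{5.1}
$$

Set $h_t(y):=t^{1-N}\mathscr H(\Gamma\cap B_{2t}(y))$. By Proposition 4.5, $h_t\ge c$ on $\{d<t\}$ for small $t$. By Fubini's theorem, the expression on the left of (5.1) equals
$$
\int_\Gamma\Big(t^{-N}\int_{B_{2t}(x)\cap\{d<t\}}\frac{\psi(u,-Dd)}{h_t}\,dy\Big)\,d\mathscr H(x).
$$
The inner expression is uniformly bounded.

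Let $x$ be as in Remark 4.6. The rescaled distance functions converge locally uniformly to $|y\cdot\nu|$, and their gradients have unit length almost everywhere. Hence the gradients converge strongly in $L^2_{\rm loc}$. Also,
$$h_t(x+ty)\to\mathscr H(\nu^\perp\cap B_2(y)),$$
which is the area of the section of $B_2$ through $y$ orthogonal to $\nu$. Integrating over these sections, we see that the inner expression tends to $\psi(u^+,-\nu)+\psi(u^-,\nu)$. Dominated convergence proves (5.1).

**Step 2 (Smooth level sets).** The functions $\chi_\Omega\min\{d/t,1\}$ belong to $W_0^{1,1}(\Omega)$. By (5.1) and density, there are $\phi_j\in C_c^\infty(\Omega)$ with $\phi_j\to\chi_\Omega$ in $L^1$ and

$$
\limsup_j\int_\Omega\psi(n,-D\phi_j)\,dx\le\int_\Gamma g_u\,d\mathscr H. \tag{5.2}
$$

We now use the scalar relaxation theorem [13, Chapter X]. For a continuous nonnegative integrand $\varphi(x,\xi)$ of linear growth on a bounded smooth open set, every test function $\phi$ is an $L^1$-limit of test functions whose $\varphi$-energies tend to $\int\varphi^{**}(x,D\phi)\,dx$. We apply this on smooth sets compactly contained in $\Omega$, where $n$ is smooth. After changing $\phi_j$, we may therefore assume that (5.2) holds with $\psi_0$ on the left-hand side.

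Put $\epsilon_j:=\|\phi_j-\chi_\Omega\|_{L^1}^{1/2}$. We have $|\{\phi_j>s\}\triangle\Omega|\le\epsilon_j$ for all $s\in(0,1)$ outside a set of measure at most $\epsilon_j$. The coarea formula and Sard's theorem then give smooth superlevel sets $\Omega_j\subset\subset\Omega$ with $|\Omega\setminus\Omega_j|\to0$ and
$$
\limsup_j\int_{\partial\Omega_j}\psi_0(n,\nu_{\Omega_j})\,d\mathscr H\le\int_\Gamma g_u\,d\mathscr H .
$$
Restricting $n$ to $\Omega_j$ does not increase the bulk energy. Dilations by factors tending to one restore the volume. ∎

### 5.2. Small drops

*Proof of Theorem 1.3(ii).* Consider optimal drops with $V_k\to0$, and rescale them by $r_k:=V_k^{1/N}$. Note that $\Lambda_{V_k}r_k\le C$. By Proposition 3.5, after translating their parts separately, the rescaled maps $u_k$ are supported in a fixed ball.

Let $c_{\mathcal W}:=\min_{z\in Z}N|\mathcal W_z|^{1/N}$. Comparison with a Wulff shape carrying a constant director gives $\mathcal E_{r_k}(u_k)\le c_{\mathcal W}+Cr_k$. In particular, $\int|\nabla u_k|^2\,dy\le Cr_k$.

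By Lemma 3.1, a subsequence converges to some $u\in\mathcal U$ with $\nabla u=0$ and $|E_u|=1$. By [1, Theorem 4.23], $u=\sum_iz_i\chi_{F_i}$, with distinct $z_i\in Z$ and disjoint sets $F_i$ of finite perimeter. Using (2.4),

$$
c_{\mathcal W}\ge\int_{J_u}g_u\,d\mathscr H=\sum_iP_{z_i}(F_i;\mathbb R^N)\ge c_{\mathcal W}\sum_i|F_i|^{(N-1)/N}.
$$

Since $\sum_i|F_i|=1$, there is only one nontrivial set $F$, and it is a Wulff shape. By (A2), it is smooth and uniformly convex. Moreover, the surface energies converge.

Lower semicontinuity on open sets now shows that $\mathscr H(J_{u_k}\setminus U)\to0$ for every neighborhood $U$ of $\partial F$. By Proposition 4.5, $\Gamma_{u_k}$ eventually lies in every such neighborhood. Outside a thin tubular neighborhood, $E_{u_k}$ then agrees with $F$.

Thus, for a small fixed $R>0$ and large $k$, all balls $B_R(x)$ with $x\in\Gamma_{u_k}$ satisfy the assumptions of Proposition 4.8. The resulting graphs are uniformly $C^{1,\beta}$, so they converge in $C^1$ to pieces of $\partial F$.

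Each short outward normal segment to $\partial F$ crosses $\Gamma_{u_k}$ only from liquid to exterior, and hence crosses it exactly once. So $\Gamma_{u_k}$ is a normal graph over $\partial F$. In particular, the drop is connected, and only one translation was involved. Since the sequence was arbitrary, the claim follows. ∎

## 6. Applications

### 6.1. Nematic and cholesteric drops

Let $N=3$ and $Z=S$. The Oseen–Frank density is

$$
2W=k_1(\operatorname{div}n)^2+k_2(n\cdot\operatorname{curl}n+q_0)^2+k_3|n\times\operatorname{curl}n|^2+(k_2+k_4)\big(\operatorname{tr}(Dn)^2-(\operatorname{div}n)^2\big),
$$

where $q_0\in\mathbb R$ is the chirality. We assume the strict Ericksen inequalities

$$
2k_1>k_2+k_4,\qquad k_2>|k_4|,\qquad k_3>0. \tag{6.1}
$$

For a positive Lipschitz function $f$ on $[-1,1]$, let $\psi_0(z,\nu):=|\nu|f(z\cdot\nu/|\nu|)$.

**Proposition 6.1 (The Lin–Poon problem).** *Under (6.1), Theorems 1.1 and 1.2 hold with $\psi$ the convex envelope of $\psi_0$. Optimal drops are connected if $q_0=0$.*

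*If $f$ is smooth and*
$$
f(t)-tf'(t)\ge0,\qquad f(t)-tf'(t)+(1-t^2)f''(t)\ge0\qquad\text{on }[-1,1],
$$
*then $\psi=\psi_0$. If both inequalities are strict, Theorem 1.3 also holds.*

*Proof.* Condition (6.1) says that the quadratic part of $W(z,\cdot)$ is positive definite on the matrices with $G^\top z=0$; see [26]. Only such matrices occur as gradients of directors. Replacing $W(z,G)$ by $W(z,(I-z\otimes z)G)+|G^\top z|^2$ therefore gives (W) without changing the energy.

With $t=z\cdot\nu$ and $|\nu|=1$, the two displayed expressions are the eigenvalues of $D_\nu^2\psi_0(z,\nu)$ on $\nu^\perp$. The remaining claims follow. ∎

**Remark 6.2.**

(a) The Rapini–Papoular energy $f(t)=1+at^2$ is convex in the above sense for $-\frac12\le a\le1$, and elliptic for $-\frac12<a<1$. For the remaining values $a>-1$, Theorem 1.2 identifies the infimum.

(b) On a fixed domain, minimizers can have point defects such as $x/|x|$. These never occur in an optimal drop. A point defect stores energy of order $r$ in $B_r$, whereas replacing that ball by the surrounding fluid costs only order $r^2$.

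### 6.2. Nonorientable directors

Suppose that $f$ is even. Both densities are then invariant under $n\mapsto-n$, and they descend to the projective plane $Z:=\{z\otimes z:z\in S\}\subset\mathbb R^{3\times3}$. Extending $W$ from tangent matrices as in the previous proof gives (W). Hence Proposition 6.1 also holds for line fields. A constant external field adds only a smooth function of the director to $L$, and is covered as well, except for the connectedness claim.
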